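\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem*{algL}{Lens Algorithm}
\numberwithin{equation}{section}

\def\rr{\mathbb R}
\def\zz{\mathbb Z}
\def\qq{\mathbb Q}
\def\cH{\mathcal H}
\def\<{\langle}
\def\>{\rangle}
\def\ve{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{Edge subdivisions suffice for strong factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove two results on strong factorization, both in every dimension.
First, any two triangulations of a polyhedron have a common subdivision which is reached from each of them by subdividing edges only. This strengthens the theorem of Adiprasito and Pak, and answers their question on dissections.
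Second, we solve Karu's game, an unweighted local form of Oda's conjecture.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $T$ be a finite geometric simplicial complex in $\rr^d$, and let $z$ be an interior point of one of its edges. The \emph{edge subdivision} at $z$ cuts every simplex containing this edge into two. It is the simplest kind of stellar subdivision. A \emph{common edge subdivision} of two triangulations is a triangulation which can be reached from each of them by finitely many such moves.

\begin{thm}[edge factorization theorem]\label{t:main}
Any two triangulations of the same polyhedron in $\rr^d$ have a common edge subdivision. If their vertices have coordinates in a subfield $K\subseteq\rr$, then all new vertices can be chosen over $K$.
\end{thm}

For $K=\qq$, the version of this theorem for fans has the following meaning.

\begin{cor}\label{c:toric}
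Two simplicial toric varieties whose fans have the same support are dominated by a third one, obtained from each by a sequence of weighted blowups of orbit closures of codimension two.
\end{cor}

Adiprasito and Pak \cite{AP} proved Theorem~\ref{t:main} with stellar subdivisions at faces of all dimensions, settling the weighted form of Oda's conjecture \cite{Oda78}. The restriction to edges is not a formal consequence of their result. A stellar subdivision inside a triangle is not a composition of edge subdivisions, and any substitute for it alters the complex on which the later moves act. Our proof does not use their theorem, although it follows their reduction to a scaling problem. The new part is a solution of that problem by induction on the dimension (Section~\ref{s:main}).

Alexander \cite{Ale30} showed that PL homeomorphic complexes are connected by edge subdivisions and their inverses, and Lutz and Nevo \cite{LN16} proved the same within the class of flag complexes. We obtain the strong form of both results.

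\begin{thm}[Alexander's conjecture for edges]\label{t:Alex}
Any two PL homeomorphic finite simplicial complexes have isomorphic iterated edge subdivisions. If both complexes are flag, then so are all the intermediate ones.
\end{thm}

A \emph{dissection} of a polyhedron in $\rr^d$ is a decomposition into finitely many $d$-simplices with disjoint interiors. An \emph{elementary dissection} cuts one of these simplices into two. The next statement appears without proof in \cite[Lemma~2.2]{Sah79}, and is posed as a problem in \cite[\S7.6]{AP}. The version with inverse moves allowed is due to Ludwig and Reitzner \cite{LR06}.

\begin{cor}\label{c:Sah}
Any two dissections of the same polyhedron can be made equal by elementary dissections.
\end{cor}

Oda's original conjecture is unweighted. It concerns unimodular fans, and each new generator must be the sum of the generators of a cone. Its weak form is known \cite{Mor96,Wlo97}, and Tschinkel and Zhang \cite{TZ26} recently proved the strong form in dimension three. \emph{We do not settle it in dimension four or higher}, see \S\ref{ss:fin-Oda}. We do prove the following unweighted statement in all dimensions.

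In \emph{Karu's game}, a position is a pair of $d$-dimensional unimodular cones in $\rr^d$. In each round, player $\mathsf A$ picks one of the cones and two of its primitive generators $u,w$, and cuts the cone in two at $u+w$. Player $\mathsf B$ then replaces this cone by one of its halves. Player $\mathsf A$ wins as soon as the two cones are equal or have disjoint interiors.

\begin{thm}[unweighted factorization game]\label{t:game}
In every dimension, player $\mathsf A$ has a winning strategy from every position.
\end{thm}

Karu \cite{Kar05}, extending work of Christensen \cite{Chr81}, proved local strong factorization along a valuation. This corresponds to a player $\mathsf B$ who follows a vector announced in advance. In the same paper he introduced the game, noted that his proof does not cover it, and pointed out that a win for $\mathsf B$ would refute Oda's conjecture. Theorem~\ref{t:game} excludes such counterexamples. To our knowledge it is new for $d\ge4$.

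\section{Basic definitions and notation}\label{s:def}

We work with fans in a finite-dimensional real vector space $V$. Unless stated otherwise they are finite and simplicial, but they need not be pure. A triangulation in $\rr^d$ is identified with the fan over it in $\rr^{d+1}$. A \emph{generator} is a nonzero vector on a ray of the fan; until Section~\ref{s:game} we rescale generators freely. An \emph{edge} is a two-dimensional cone. The edge subdivision with \emph{center} $z$ in the relative interior of an edge $\<u,w\>$ replaces each cone containing this edge by the two cones obtained by substituting $z$ for $u$ or for $w$. All our centers are obtained from the input by linear algebra, so they are defined over $K$ whenever the input is.

We write $|\Sigma|$ for the support of $\Sigma$. The \emph{carrier} of a point is the smallest cone containing it. The \emph{star} of a cone consists of all cones containing it, and their faces. The fan $y*T$ consists of the cones $\tau$ and $\<y,\tau\>$, for $\tau\in T$. An edge subdivision of a subfan is always performed on the whole fan, and a subfan keeps its name when it is subdivided. Note that $y*T$ remains of this form as long as all centers in $|y*T|$ lie in $|T|$.

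A function $\varphi$ on $|\Sigma|$ is \emph{strictly convex} for a possibly nonsimplicial fan $\Sigma$ if for each $\sigma\in\Sigma$ there is a linear form $\ell_\sigma$ on $V$ such that $\ell_\sigma\le\varphi$ on $|\Sigma|$, with equality exactly on $\sigma$. If such a function exists, $\Sigma$ is \emph{regular}. The next two lemmas are standard, cf.\ \cite{AI15} and \cite{Ale30,LN16}, respectively.

\begin{lemma}\label{l:regular}
\begin{enumerate}
\item Subfans and edge subdivisions of a regular fan are regular. If $y*T$ is regular, then the image of $T$ in $V/\rr y$ is a regular fan.
\item Given finitely many linear forms, every fan $\Sigma$ has a regular iterated edge subdivision on whose cones none of these forms changes sign. In particular, it can be made to refine any given fan with support $|\Sigma|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $\varphi$ is strictly convex for a fan, and $\psi$ is strictly convex for the restriction of some refinement to each cone of that fan. Then $\varphi+\ve\psi$ is strictly convex for the refinement when $\ve>0$ is small, since the inequalities need to be checked only at the generators. For an edge subdivision, take the piecewise linear $\psi$ which is $-1$ at the center and $0$ at the other generators. For the quotient, use the function induced by $\varphi-\ell_{\<y\>}$. This proves (i).

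For (ii), enlarge the set of forms $f_1,\dots,f_N$ so that each cone of $\Sigma$ is an intersection of halfspaces $\pm f_i\ge0$. For each $i$ in turn, subdivide every edge on which $f_i$ changes sign, at a zero of $f_i$. This creates no new edge of this kind. The argument above gives a function $\psi$ which is strictly convex for the resulting subdivision of each cone of $\Sigma$, and hence of each cell of the arrangement lying in $|\Sigma|$. Now take $\sum|f_i|+\ve\psi$.
\end{proof}

\begin{lemma}\label{l:bary}
Any nonzero point of $|\Sigma|$ can be made a generator by edge subdivisions. The barycentric subdivision of $\Sigma$ is an iterated edge subdivision.
\end{lemma}

\begin{proof}
If $x=x_1u_1+\dots+x_ku_k$ in its carrier and $k\ge2$, then subdividing at $x_1u_1+x_2u_2$ lowers $k$.

For the second claim, let $u_1,u_2,\dots$ be all the generators, and let $c_F$ be the sum of the generators of a cone $F$. For $j=2,3,\dots$, subdivide the edges $\<c_F,u_j\>$ at $c_F+u_j$, in order of nonincreasing $\dim F$. Here $F$ runs over the nonzero cones generated by some of $u_1,\dots,u_{j-1}$ such that $F'=\<F,u_j\>\in\Sigma$. For a chain $0=F_0\subset F_1\subset\dots\subset F_k$, this cuts $\<c_{F_1},\dots,c_{F_k},u_j\>$ into the cones of the chains $F_1\subset\dots\subset F_i\subset F_i'\subset\dots\subset F_k'$, $0\le i\le k$. Thus after stage $j$, the subfan on $u_1,\dots,u_j$ is barycentrically subdivided.
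\end{proof}

\section{Scaled fans, preparation}\label{s:prep}

Anchors, scaling, ray-centric subdivisions and shedding are taken from \cite{AP}, and we restate them in a local form. Circuits and their ordering come from Morelli's theory of cobordisms \cite{Mor96}.

\subsection{Anchors, circuits and slopes}
Fix a nonzero vector $e\in V$, the \emph{anchor}. Lines and segments parallel to $e$ are \emph{vertical}. A cone $\sigma$ is \emph{dependent} if its span contains $e$, and \emph{independent} otherwise. In the first case, expand $e$ in the generators of $\sigma$. The generators with nonzero, positive and negative coefficients span faces $\delta$, $\delta_+$ and $\delta_-$, respectively. We call $\delta$ the \emph{circuit} of $\sigma$. A face of $\sigma$ is dependent if and only if it contains $\delta$.

A cone is \emph{scaled} if it is independent, or if each of $\delta_+$ and $\delta_-$ has at most one generator. A fan is scaled if all its cones are. Thus a scaled circuit is either a ray $\<\pm e\>$, or an edge $\<u,w\>$ with $e=u-w$.

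Suppose a strictly convex function is given. The \emph{slope} of a circuit $\delta$ is $m(\delta):=\ell_\sigma(e)$, where $\sigma$ is any cone containing $\delta$. It does not depend on $\sigma$.

\begin{lemma}\label{l:slope}
Let $\sigma,\sigma'$ be dependent cones with different circuits $\delta,\delta'$. Suppose that $x\in\sigma$ has positive coordinates at all generators of $\delta_+$, and that $x+se\in\sigma'$ for some $s\ge0$. Then $m(\delta)<m(\delta')$.
\end{lemma}

\begin{proof}
For small $\ve>0$, the point $x-\ve e$ lies in $\sigma$ and its carrier contains $\delta$. So it does not lie in $\sigma'$. Hence $\ell_\sigma-\ell_{\sigma'}$ is positive at $x-\ve e$ and nonpositive at $x+se$. It is therefore negative at $e$.
\end{proof}

\subsection{Ray-centric subdivisions}
Let $\Phi$ be a scaled subfan of $\Sigma$, and let $z$ lie in the relative interior of an independent edge of $\Sigma$. If $z\in|\Phi|$, let $I$ be the connected component of $z$ in $|\Phi|\cap(z+\rr e)$. Otherwise, let $I=\{z\}$. The \emph{ray-centric subdivision} at $z$ relative to $\Phi$ consists of subdivisions at all points of $I$ whose carrier is independent, in any order.

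\begin{lemma}\label{l:ray}
All these subdivisions are edge subdivisions, and $\Phi$ is again scaled after them.
\end{lemma}

\begin{proof}
We may assume $z\in|\Phi|$. Let $\pi\colon V\to V/\rr e$ be the projection. It maps a scaled cone onto a simplicial cone, and faces onto faces. Along $I$, points with an independent carrier alternate with open intervals with a dependent carrier, and the former carriers are faces of the adjacent latter ones. The image of each carrier contains $\pi(z)$ in its relative interior. So all carriers have the same two-dimensional image, and the independent ones are edges.

Let $\sigma\in\Phi$ be a dependent cone containing one of these edges. If this edge has no generator in the circuit of $\sigma$, then it is the only edge of $\sigma$ to be subdivided, and both halves contain the circuit. Otherwise the circuit is an edge $\<u,w\>$, and $I$ crosses a face $\<u,w,l\>$ of $\sigma$. The centers in $\sigma$ are then $z_u\in\<u,l\>$ and $z_w\in\<w,l\>$. Each of the three pieces of $\sigma$ contains one of the scaled circuits $\<u,w\>$ and $\<z_u,z_w\>$.
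\end{proof}

\subsection{Shedding}

\begin{lemma}\label{l:shed}
Let $C$ be a simplicial cone, and let $c$ be a point of its relative interior. Let $\Sigma$ be a regular fan with support $C$, scaled for the anchor $c$. Then $\Sigma$ is obtained from $c*(\Sigma|_{\partial C})$ by subdividing edges containing $c$.
\end{lemma}

\begin{proof}
All maximal cones are dependent, and every circuit is either $\<c\>$ or an edge. We use regularity only through the following consequence of Lemma~\ref{l:slope}:
\begin{itemize}
\item[$(*)$] if $\delta\ne\<c\>$ is a circuit and a maximal cone contains $\delta_+$, then the circuit of this cone is $\delta$, is $\<c\>$, or has greater slope than $\delta$.
\end{itemize}
If $\<c\>$ is the only circuit, then $\Sigma=c*(\Sigma|_{\partial C})$. Otherwise, take a circuit $\<u,w\>$ of greatest slope among the edges, with $u=w+c$. By $(*)$, each maximal cone containing $u$ has $w$ or $c$ as a generator. It cannot have both. Since $u$ is interior to $C$, every cone of codimension one containing $u$ lies in two maximal cones. It follows that the maximal cones containing $u$ come in pairs $\<u,w,G\>$ and $\<u,c,G\>$.

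Replace each pair by its union $\<w,c,G\>$. We get a scaled fan with the same boundary and one generator fewer, whose edge subdivision at $u$ is $\Sigma$. Its new maximal cones have circuit $\<c\>$, so $(*)$ still holds with the old slopes. The result follows by induction.
\end{proof}

\section{Proof of the edge factorization theorem}\label{s:main}

Most of this section is devoted to the following statement.

\begin{prop}\label{p:scale}
For every anchor, every regular fan has a scaled iterated edge subdivision.
\end{prop}

We use induction on the largest dimension $d$ of a cone, the ambient space and the anchor being arbitrary. For $d\le1$ there is nothing to do. Assume that the proposition holds below dimension $d$.

\subsection{Lenses}
A \emph{lens} with \emph{apex} $y$ and \emph{base} $T$ is a fan $\Lambda=y*T$ such that
\begin{itemize}
\item[(L1)] all cones of $T$ are independent;
\item[(L2)] in each dependent cone of $\Lambda$, the coefficient of $y$ in $e$ is positive;
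\item[(L3)] every vertical line meets $|\Lambda|$ in a convex set.
\end{itemize}
These conditions survive any subdivision of the base. A lens can therefore wait for its turn while its neighbors subdivide its base, however often they do so.

\begin{lemma}\label{l:lens}
Let $\Sigma$ be a regular fan of dimension at most $d$, in which each of $\pm e$ is either a generator or outside the support. Let $\Phi\subseteq\Sigma$ be scaled, and let $\Lambda=y*T\subseteq\Sigma$ be a lens sharing no dependent cone with $\Phi$. Then $\Phi\cup\Lambda$ can be made scaled by edge subdivisions, so that every center is joined to a point of $|\Lambda|$ by a vertical segment in $|\Phi|\cup|\Lambda|$, possibly of length zero.
\end{lemma}

\begin{proof}
If $y$ is parallel to $e$, then $\Lambda$ is already scaled. Otherwise, the image of $T$ in $V/\rr y$ is regular of dimension less than $d$. By induction, some sequence of edge subdivisions makes it scaled for the image of $e$. Carry out the corresponding sequence on $T$, replacing each move by the ray-centric subdivision relative to $\Phi$. This is allowed by (L1). The segment $I$ of such a subdivision meets $|\Lambda|$ in a convex set by (L3). This set is a single point, because $|\Phi|\cap|\Lambda|$ is a union of independent cones. So $\Lambda$ undergoes only the prescribed subdivisions, and $\Phi$ stays scaled.

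In every dependent cone of $\Lambda$ we now have
\[
e=\gamma y+\alpha t-\beta t',\qquad \gamma>0,\quad \alpha,\beta\ge0,
\]
where $t,t'$ are generators in $T$, and terms with zero coefficient are omitted. If the cone is not scaled, then $\alpha>0$. In that case also $\beta>0$, since $e$ is not interior to an edge.

Choose an unscaled circuit $\delta=\<y,t,t'\>$ of $\Lambda$ of greatest slope. Perform the ray-centric subdivision at $z=\gamma y+\alpha t$, relative to the subfan $\Phi'$ formed by $\Phi$ and all scaled cones of $\Lambda$. For small $\ve>0$ the point $z-\ve e$ has carrier $\delta\notin\Phi'$. So all centers have the form $z+se$ with $s\ge0$. By Lemma~\ref{l:slope}, none of them lies in an unscaled cone of $\Lambda$ with a circuit other than $\delta$. A cone containing $\delta$ contains only the center $z$, and both of its halves have the scaled circuit $\<z,t'\>$. Finally, $\Phi'$ stays scaled by Lemma~\ref{l:ray}. Thus $\Lambda$ has one unscaled circuit fewer. Repeat until none is left.
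\end{proof}

\subsection{Scaling by edges: Lens Algorithm}

\begin{algL}\ \\
\underline{Input}: a regular fan of dimension $d$, and an anchor $e$.\\
\underline{Output}: a scaled iterated edge subdivision.
\end{algL}

\step{Step 1.} Use Lemma~\ref{l:bary} to make generators of those vectors $\pm e$ which lie in the support. Call the result $\Sigma_0$, and pass to its barycentric subdivision. We treat the cones of $\Sigma_0$ in order of nondecreasing dimension, maintaining two properties:
\begin{itemize}
\item[(a)] the subfan $\Phi$ covering the treated cones is scaled;
\item[(b)] the subdivision of each untreated cone $C$ has the form $c*T$, where $c$ is the barycenter of $C$ and $|T|=\partial C$.
\end{itemize}
Let $C=\<u_1,\dots,u_k\>$ be the next cone, with $c=u_1+\dots+u_k$. Note that $T\subseteq\Phi$. All centers used below lie in $|\Phi|\cup C$, so (b) is preserved for the other untreated cones. If $C$ is independent, or if $c$ is parallel to $e$, then $c*T$ is already scaled and we go on to the next cone.

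Otherwise, write $e=\sum r_iu_i$, and let $F_i$ be the facet of $C$ opposite to $u_i$. Let $T_+$ and $T_-$ be the subfans of $T$ covering the facets with $r_i>0$ and with $r_i<0$, respectively. Both consist of independent cones. For a dependent cone of $c*T$, denote by $\gamma$ the coefficient of $c$ in $e$. If the cone lies in $\<c,F_i\>$, then $\gamma=r_i$.

\step{Step 2.} By induction, choose edge subdivisions which make the image of $T_-$ in $V/\rr c$ scaled for the image of $e$. Perform them on $T_-$ as ray-centric subdivisions relative to $\Phi$. A vertical line meets $|T_-|$ at most once, namely where it leaves $C$ in the direction $e$. So $T_-$ undergoes only the prescribed subdivisions. All centers lie in $|\Phi|$, so the subdivision of $C$ is still of the form $c*T$. Let $\Gamma$ denote this subdivision as it is at the end of Step~2.

\step{Step 3.} We cover the unscaled part of $\Gamma$ by lenses, according to the sign of $\gamma$. A dependent cone with $\gamma=0$ has its circuit in $T$, and is scaled.

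The cones with $\gamma>0$ are the dependent cones of $\Lambda_0:=c*T_+$; omit $\Lambda_0$ if no $r_i$ is positive. Conditions (L1) and (L2) are clear. A point $x=\sum x_iu_i\in C$ lies in $|\Lambda_0|$ exactly when
\[
h(x):=\min_i x_i
\]
is attained at an index with $r_i>0$. This property passes from $x$ to every $x-se\in C$ with $s>0$, which gives (L3).

In a cone with $\gamma<0$, Step~2 gives $e=\gamma c+\alpha t-\beta t'$ with $\alpha,\beta\ge0$. If the cone is not scaled, then $\beta>0$, and then $\alpha>0$ since $-e$ is not interior to an edge. Let $\delta_1,\dots,\delta_N$ be the unscaled circuits with $\gamma<0$. Each $(\delta_j)_+$ is thus a ray $\<y_j\>$. The star $\Lambda_j$ of $\delta_j$ in $\Gamma$ satisfies (L1) and (L2), with apex $y_j$. To check (L3), take two points of the star on a vertical line. They become equal after adding suitable vectors of $\delta_j$, so they lie in one cone containing $\delta_j$.

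Let $\Phi_0$ consist of $\Phi$, the scaled dependent cones of $\Gamma$ with $\gamma\le0$, and their faces. The subfans $\Phi_0,\Lambda_0,\dots,\Lambda_N$ cover $\Phi\cup\Gamma$, and no two of them share a dependent cone. Both facts persist under subdivision.

\step{Step 4.} The function $h$ is concave on $C$ and linear on the cones of $\Gamma$. Its derivative along $e$ in a dependent cone is $\gamma$. Subtract a large multiple of $h$ from a strictly convex function for $\Gamma$. The result is strictly convex, and circuits with $\gamma>0$ now have smaller slopes than circuits with $\gamma<0$. Number the $\delta_j$ so that $m(\delta_1)\le\dots\le m(\delta_N)$. For $j=0,\dots,N$, apply Lemma~\ref{l:lens} to $\Phi_j$ and $\Lambda_j$, and put $\Phi_{j+1}:=\Phi_j\cup\Lambda_j$.

We must check that $\Lambda_l$ is still a lens when its turn comes. It suffices to show that for $j<l$, a center $x\in|\Lambda_l|$ used for $\Lambda_j$ lies in the base of $\Lambda_l$. Suppose instead that $x$ has a positive coordinate at $y_l$. For small $\ve>0$, the carrier of $x-\ve e$ in $\Gamma$ contains $\delta_l$, so this point is outside $|\Phi_j|\cup|\Lambda_j|$. The vertical segment given by Lemma~\ref{l:lens} therefore ends at a point $x+se\in|\Lambda_j|$ with $s\ge0$. This point lies in a dependent cone of $\Gamma$ whose circuit is $\delta_j$ if $j\ge1$, and has $\gamma>0$ if $j=0$. By Lemma~\ref{l:slope}, the slope of this circuit exceeds $m(\delta_l)$, a contradiction.

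Now $\Phi_{N+1}$ is scaled and covers $|\Phi|\cup C$, so (a) is restored. Repeat with the next cone of $\Sigma_0$. This completes the algorithm and the proof of Proposition~\ref{p:scale}. \qed

\subsection{Proof of Theorem~\ref{t:main} and Corollary~\ref{c:toric}}
Let $A_0$ and $B_0$ be any two fans with the same support. Let $A$ be the barycentric subdivision of $A_0$, and let $B$ be a regular iterated edge subdivision of $B_0$ which refines $A_0$. We treat the cones of $A_0$ in order of nondecreasing dimension. Throughout, $A$ and $B$ agree on the treated cones, and $A|_C=c*(A|_{\partial C})$ for each untreated cone $C$ with barycenter $c$.

Let $C$ be the next cone. By Proposition~\ref{p:scale}, edge subdivisions make $B|_C$ scaled for the anchor $c$. Apply them to $B$, and apply those with center in $\partial C$ to $A$ as well. Both properties are preserved, so now $A|_C=c*(B|_{\partial C})$. By Lemma~\ref{l:shed}, edge subdivisions of $A$ with centers in the relative interior of $C$ turn $A|_C$ into $B|_C$. These centers are outside the treated cones, and meet the other untreated cones only in their boundaries. So both properties hold again. When all cones are treated, we have $A=B$. \qed

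\section{PL homeomorphisms and dissections}\label{s:appl}

\begin{proof}[Proof of Theorem~\ref{t:Alex}]
We use the reduction in \cite[\S6]{AP}, attributed there to Anderson and Mn\"ev. Realize the two complexes $A,B$ geometrically, and let $f\colon|A|\to|B|$ be a PL homeomorphism. By Lemma~\ref{l:regular}, $A$ has an iterated edge subdivision $A'$ on whose simplices $f$ is affine. Then $f(A')$ and $B$ triangulate the same polyhedron. Apply Theorem~\ref{t:main}, and transport the subdivisions of $f(A')$ back to $A'$. The last assertion holds because edge subdivisions preserve flagness \cite{LN16}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:Sah}]
An edge subdivision of a triangulation of a $d$-polytope is a sequence of elementary dissections. Take the arrangement of all facet hyperplanes of the simplices in both dissections. By Lemma~\ref{l:regular}, we can triangulate each simplex by edge subdivisions so that every piece lies in a closed chamber. Each chamber in the polyhedron lies in exactly one simplex of each dissection, and so receives two triangulations. Apply Theorem~\ref{t:main} to each chamber separately.
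\end{proof}

\section{The unweighted game}\label{s:game}

We prove Theorem~\ref{t:game} by induction on $d$. The case $d=1$ is trivial, so let $d\ge2$ and assume the theorem in lower dimensions. Generators are now primitive. To \emph{bisect} $u,w$ means to cut at $u+w$. A cone is \emph{adapted} to a linear form, or to its kernel, if the form does not change sign on it.

The plan is that of \cite{TZ26}, with roots in \cite{Chr81,Kar05}: lower the largest coordinate of an anchor, and project along the anchor once this coordinate is $1$. For $d\ge4$, cutting a cone which attains the maximum can create new facets which attain it too. We avoid such cuts by playing on smaller faces and aiming only for a common generator.

\subsection{Common generators}
The first lemma is the procedure of De~Concini and Procesi \cite{DP85}.

\begin{lemma}\label{l:cut}
By bisections within a face of one of the cones, $\mathsf A$ can make this face adapted to any integral linear form $\lambda$.
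\end{lemma}

\begin{proof}
If it is not adapted, bisect two generators at which $\lambda$ takes its largest value $P>0$ and its smallest value $-Q<0$. One of them is replaced by a generator with value strictly between $-Q$ and $P$. So either $P+Q$ drops, or fewer generators have an extreme value.
\end{proof}

\begin{lemma}\label{l:common}
If the two cones have a common generator $v$, then $\mathsf A$ can win.
\end{lemma}

\begin{proof}
First $\mathsf A$ plays a winning strategy for the images of the cones in $\zz^d/\zz v$. If the images end up with disjoint interiors, then so do the cones. Otherwise the cones are $\sigma=\<v,u_1,\dots,u_{d-1}\>$ and $\tau=\<v,u_1+k_1v,\dots,u_{d-1}+k_{d-1}v\>$. The $k_i$ are the values of a linear form on the common image. Apply Lemma~\ref{l:cut} to this form, making each move in both cones; $\mathsf B$ loses unless the two choices match. So we may assume by symmetry that all $k_i\ge0$.

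If $k_i>0$, bisect $v,u_i$ in $\sigma$. In the coordinates of $\sigma$, the cone $\tau$ satisfies $x_v\ge x_i$, while the half not containing $v$ satisfies $x_v\le x_i$. So $\mathsf B$ must choose the other half, which lowers $k_i$ by one. Eventually $\sigma=\tau$.
\end{proof}

\subsection{Weights and height}
Call the two cones $\sigma$ and $\tau$. Applying Lemma~\ref{l:cut} to $\tau$ and the facet normals of $\sigma$, we may assume $\tau\subseteq\sigma$. Fix the anchor $e$ to be the difference of two generators of $\sigma$. It is primitive, and no later cone contains $e$ or $-e$. We will not use the inclusion again.

If $e=\sum r_iu_i$ in the generators of a cone, we call $r_i$ the \emph{weight} of $u_i$. Weights of both signs occur. The weight of a rational hyperplane is $|\lambda(e)|$, where $\lambda$ is its primitive normal. The facet opposite to $u_i$ thus has weight $|r_i|$. Bisecting $u_i,u_j$ cuts along a hyperplane of weight $|r_i-r_j|$, and
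\begin{equation}\label{eq:weights}
r_iu_i+r_ju_j=r_i(u_i+u_j)+(r_j-r_i)u_j.
\end{equation}
The \emph{height} of a position is the largest $|r_i|$ in the two cones.

\begin{lemma}\label{l:one}
From a position of height $1$, player $\mathsf A$ can win.
\end{lemma}

\begin{proof}
Bisecting two generators of equal nonzero weight makes one of these weights zero. So we may assume that both cones are scaled, with $e=u-w$ for two generators $u,w$. Their images in $\zz^d/\zz e$ are then unimodular cones.

As in \cite{Kar05}, a bisection of the image can be lifted so that the cone is again scaled and projects onto one of the halves. This is clear unless the bisection involves the common image of $u,w$ and the image of a third generator $l$. In that case bisect $u,l$, and if $\mathsf B$ discards $u$, bisect $w,l$ as well. By induction, we may therefore assume that both cones have the same image $\<b_1,\dots,b_{d-1}\>$.

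Let $D_i$ be the set of all $k$ such that $p-q=ke$ for some generators $p$ of $\sigma$ and $q$ of $\tau$ over $b_i$. It consists of consecutive integers. If some $D_i$ contains $0$, apply Lemma~\ref{l:common}. If all $D_i$ are positive, the cones are separated by the hyperplane through the lowest generators of $\sigma$ over $b_1,\dots,b_{d-1}$. The case when all are negative is symmetric.

Otherwise, let $D_i$ contain the largest value $P>0$, and $D_j$ the smallest value $-Q<0$. Lift the bisection of $b_i,b_j$ to both cones. Player $\mathsf B$ loses unless the images again agree. One of $D_i,D_j$ is then replaced by a subset of $D_i+D_j\subseteq[1-Q,P-1]$, and the other sets can only shrink. This terminates as in Lemma~\ref{l:cut}.
\end{proof}

The next lemma extends to all dimensions, for a single cone, the controlled adaptation of \cite[\S4]{TZ26}.

\begin{lemma}\label{l:control}
Let $H$ be a hyperplane of weight $n$, and let all weights of a cone be less than $n$ in absolute value. Then $\mathsf A$ can make the cone adapted to $H$, cutting only along $H$ and along hyperplanes of weight less than $n$.
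\end{lemma}

\begin{proof}
Let $\lambda$ be the primitive normal of $H$, and put $\lambda_k=\lambda(u_k)$. Fix $i,j$ such that $\lambda_i>0$ is largest and $\lambda_j<0$ is smallest. We bisect only pairs on which $\lambda$ has opposite signs, so no new generator has an extreme value. As in Lemma~\ref{l:cut}, it suffices to force the loss of a generator with an extreme value.

If $r_ir_j\ge0$, bisect $u_i,u_j$. Otherwise $r_i\lambda_i$ and $r_j\lambda_j$ have the same sign. Suppose that some $r_k\lambda_k$ has the opposite sign. By symmetry, assume $\lambda_k<0$. Then $r_ir_k>0$, and we bisect $u_i,u_k$. Either $u_i$ is lost, or its weight becomes $r_i-r_k$. In the latter case, either now $r_ir_j\ge0$, or $|r_i|+|r_j|$ has dropped. So this move is repeated only finitely often.

There remains the case when $r_ir_j<0$ and no such $k$ exists. Then
\[
|r_i-r_j|=|r_i|+|r_j|\le\sum_k|r_k\lambda_k|=|\lambda(e)|=n.
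\]
If the inequality is strict, bisect $u_i,u_j$. If not, then $\lambda_i=1$, $\lambda_j=-1$, and $r_k\lambda_k=0$ for all other $k$. If another $\lambda_k$ is nonzero, then it is extreme and $r_k=0$; bisect $u_k$ with whichever of $u_i,u_j$ has the opposite value. Otherwise bisect $u_i,u_j$. This cuts along $H$ and ends the process.
\end{proof}

\subsection{Lowering the height}
Together with Lemma~\ref{l:one}, the following statement proves Theorem~\ref{t:game}.

\begin{prop}\label{p:height}
From a position of height $n\ge2$, player $\mathsf A$ can force a win or a position of smaller height.
\end{prop}

\begin{proof}
A generator is \emph{heavy} if its weight is $\pm n$, and a cone is heavy if it has a heavy generator. Let $\cH$ be the set of facet hyperplanes of weight $n$ in the initial position. Until Lemma~\ref{l:common} applies, $\mathsf A$ cuts only along members of $\cH$ and along hyperplanes of weight less than $n$. So the height stays at most $n$, and all facet hyperplanes of weight $n$ belong to $\cH$.

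Give a pair formed by one of the two cones and a hyperplane $H\in\cH$ the score $2$ if $H$ meets the interior of the cone, $1$ if $H$ is a facet hyperplane, and $0$ otherwise. No score ever increases. It thus suffices to show that when $\tau$, say, is heavy, $\mathsf A$ can force a win or a drop in some score. We assume from now on that no score drops, and show that $\mathsf A$ wins.

\step{Step 1. Moves in a heavy cone.} Bisecting two heavy generators of equal weight would lower a score. So each cone has at most one generator of weight $n$, and at most one of weight $-n$. For a heavy cone $\rho$, let $F(\rho)$ be the face spanned by the generators with $|r_i|<n$. Let the \emph{core} $C(\rho)$ be the face spanned by those with $0<|r_i|<n$. The core is nonzero, since $e$ is primitive.

Let $p$ be heavy, and let $t$ be a generator of the core whose weight has the same sign as that of $p$. Then $\mathsf A$ may bisect $p,t$. To keep the facet hyperplane opposite to $p$, player $\mathsf B$ must replace $p$ by $p+t$. By \eqref{eq:weights}, this reverses the sign of the weight of $t$, and changes neither $F(\rho)$ nor $C(\rho)$. We draw three consequences.
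\begin{enumerate}
\item Player $\mathsf A$ can give all nonzero weights on $F(\rho)$ the same sign, after which any bisection in $F(\rho)$ is allowed. So $\mathsf A$ can play freely in $F(\rho)$, and this face only shrinks.
\item If $p$ is the only heavy generator, then $\mathsf A$ can reach the \emph{normal form}
\begin{equation}\label{eq:normal}
np=\pm e+\sum_t a_tt,\qquad 0<a_t<n,
\end{equation}
where $t$ runs over the generators of the core.
\item If there are two heavy generators $p,q$, and $t$ is a generator of the core, then $\mathsf A$ can replace them by $p+kt$ and $q+kt$ for any $k\ge0$, by using $p$ and $q$ alternately.
\end{enumerate}

\step{Step 2. Moving only in $\tau$, player $\mathsf A$ can force a win or $C(\tau)\subseteq\sigma$.} The cone $\sigma$ is given by inequalities $\lambda\ge0$, with $\lambda$ integral and $|\lambda(e)|\le n$. By (i) and Lemma~\ref{l:cut}, make $F(\tau)$ adapted to all of them. If $C(\tau)\not\subseteq\sigma$, then $\lambda(t)<0$ for one of these forms and a generator $t$ of the core. Hence $\lambda\le0$ on $F(\tau)$. If $\tau$ has one heavy generator $p$, then \eqref{eq:normal} gives $n\lambda(p)<n$, so $\lambda(p)\le0$. If it has two, (iii) makes $\lambda$ negative on both. In either case $\lambda\le0$ on $\tau$, and $\mathsf A$ has won.

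\step{Step 3. Preparing $\sigma$.} It remains to reach a position from which Step~2 cannot end with $C(\tau)\subseteq\sigma$. Fix a facet hyperplane $H\in\cH$ of $\tau$. At all times $C(\tau)\subseteq F(\tau)\subseteq H$. We need one observation:
\begin{itemize}
\item[$(**)$] if $\sigma$ is adapted to $H$ and $C(\tau)\subseteq\sigma$, then $\sigma$ has a heavy generator outside $H$.
\end{itemize}
Indeed, $C(\tau)$ lies in the face $\sigma\cap H$, and modulo $n\zz^d$ the vector $e$ is an integral combination of the generators of $C(\tau)$. So the weights of the generators of $\sigma$ outside $H$ are divisible by $n$. They are not all zero, since $e\notin H$.

Suppose that $\sigma$ is not heavy. Then it is adapted to $H$, for otherwise Lemma~\ref{l:control} would lower a score. By $(**)$, Step~2 wins.

Suppose now that $\sigma$ is heavy. We first force $F(\sigma)\cap F(\tau)=\{0\}$. Let $W\ne0$ be the span of this intersection, and note that $\dim W<d$. By (i), make both faces adapted to a set of integral forms defining $W$. Then each of them meets $W$ in a face. Unless the dimension of the intersection has already dropped, these are two unimodular cones spanning $W$, and $\mathsf A$ plays a winning strategy for them. If they become equal, Lemma~\ref{l:common} applies. Otherwise the dimension of the intersection drops, and we repeat.

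We can now fix a linear form $\mu$ which is positive on $F(\sigma)\smallsetminus\{0\}$ and negative on $F(\tau)\smallsetminus\{0\}$. If $\sigma$ has two heavy generators, use (iii) to make $\mu$ positive on both. Then $\sigma\cap F(\tau)=\{0\}$, and Step~2 wins.

So let $p$ be the only heavy generator of $\sigma$. If $\sigma$ is adapted to $H$, then $C(\tau)\subseteq\sigma$ would give $p\notin H$ by $(**)$. Then $C(\tau)\subseteq\sigma\cap H\subseteq F(\sigma)$, which is impossible. Again Step~2 wins.

Finally, suppose that $H$ meets the interior of $\sigma$. As no score drops, this remains true. Make $F(\sigma)$ adapted to $H$, and pass to the normal form. For a suitable sign of the primitive normal $\lambda$ of $H$, equation \eqref{eq:normal} gives
\[
n\lambda(p)=n+\sum_t a_t\lambda(t).
\]
Since $\lambda$ changes sign on $\sigma$ but not on $F(\sigma)$, we must have $\lambda\le0$ on $F(\sigma)$, $\lambda(p)=1$, and $\lambda=0$ on $C(\sigma)$.

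Let $t$ be a generator of $C(\sigma)$. Let $z$ be a generator with $\lambda(z)<0$; it has weight zero. Bisect $t,z$. If $\mathsf B$ discarded $t$, the new core would contain $t+z$, where $\lambda<0$. Passing to the normal form would then make $\sigma$ adapted to $H$. So $\mathsf B$ replaces $z$ by $z+t$, and the weights do not change. Repeating this, $\mathsf A$ replaces every such $z$ by $z+kt$, with $k$ large. Now $\sigma\cap H$ is spanned by some generators of $F(\sigma)$ and by the vectors $z+kt+|\lambda(z)|p$. The form $\mu$ is positive on all of them. Since $F(\tau)\subseteq H$, we get $\sigma\cap F(\tau)=\{0\}$, and Step~2 wins.
\end{proof}

\section{Final remarks and open problems}\label{s:finrem}

\subsection{Removing the weights}\label{ss:fin-Oda}
Proposition~\ref{p:scale} is false for unimodular subdivisions, so the proof of Theorem~\ref{t:main} cannot be made unweighted as it stands. Take the cone $\<v_1,v_2,v_3\>$ on a lattice basis, and let $e=v_1+2v_2-2v_3$. Every unimodular subdivision has a cone $\<v_1,u,u'\>$. Reducing modulo $v_1$ shows that the weights of $u$ and $u'$ are even and nonzero. The weight of $v_1$ is then odd, and the cone is not scaled. A similar obstruction to smooth equidimensional models appears in \cite{AK00}.

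\subsection{From the game to fans}
In Section~\ref{s:game}, each move is chosen for one pair of cones. In a fan, the same move cuts all cones around an edge, and each of them overlaps many cones of the other fan. We do not know how to coordinate these choices for $d\ge4$. The following question keeps only the second difficulty.

\begin{question}
Consider two dissections of the same region into $d$-dimensional unimodular cones, not necessarily face to face. Can they be made equal by bisecting one cone at a time?
\end{question}

\subsection{Number of moves}
The Lens Algorithm calls itself in lower dimension for every lens, on bases which keep growing. We have no good bound on its length. Does Theorem~\ref{t:main} hold with polynomially many edge subdivisions when $d$ is fixed? In Theorem~\ref{t:game}, K\"onig's lemma shows that the number of rounds is bounded in terms of the initial position, but we have not estimated this bound.

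\end{document}
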